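\documentclass[12pt]{amsart}
\usepackage{amssymb, latexsym}
\usepackage{amsthm}
\usepackage[english]{babel}
\newtheorem{tw}{Theorem}[section]
\newtheorem{lem}[tw]{Lemma}
\newtheorem{wn}[tw]{Corollary}
\newtheorem{fakt}[tw]{Fact}
\newtheorem{df}[tw]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Rz}{\mathbb{R}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\supp}{\operatorname{supp}}

\numberwithin{equation}{section}

\begin{document}
\title[Lipschitz perturbations and separable duals]{Lipschitz perturbations of isometries between spaces with separable duals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve in the negative the Lipschitz isomorphism problem for Banach spaces with separable duals. For every $M>1$ there is an $M$-bi-Lipschitz bijection between two isomorphic preduals of $\ell_1\oplus\ell_2$, one containing a complemented Hilbert space and the other $c_0$-saturated. There is also such a bijection between two non-isomorphic subspaces of $C(\om^\om)$, and there are two Lipschitz isomorphic, non-isomorphic spaces with duals isomorphic to $\ell_1$. In the opposite direction, a Banach space which admits a $1.003$-bi-Lipschitz bijection onto a separable space $C_0(K)$ is linearly isomorphic to it.
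\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that an arbitrarily small Lipschitz perturbation of the isometry condition can change the isomorphic type of a Banach space with separable dual, and even of a subspace of $C(K)$ with $K$ countable. All spaces are real, subspaces are closed, and $C(\om^\om)$ stands for $C([0,\om^\om])$. We work with the following notion.

\begin{df}
Let $M\geq1$. A bijection $T$ between Banach spaces is $M$-bi-Lipschitz if $\Lip T\leq M$ and $\Lip T^{-1}\leq M$. Two spaces are Lipschitz isomorphic if there is such a bijection between them for some $M$.
\end{df}

\noindent These are the $\mu$-isometries of G\'orak \cite{Gor} for $\mu(t)=Mt$. He asks which perturbations of the isometry condition still determine the linear structure, in general and within particular classes of spaces. For $M=1$ the Mazur--Ulam theorem gives a linear isometry. By \cite{LinSzan}, no $M>1$ does so in general. If both spaces are of the form $C_0(K)$, then $M$ close to $1$ suffices \cite{Jarosz,DutKal,Gor}, and Galego and Porto da Silva \cite{GalSil} reached the optimal condition $M<\sqrt2$.

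For other classes the most one can hope for is a linear isomorphism. Whether a Lipschitz isomorphism provides one is the Lipschitz isomorphism problem; see the survey \cite{GLZ}. Aharoni and Lindenstrauss \cite{AL} found a nonseparable counterexample. Separable ones were found only recently by OpenAI \cite{OAI1,OAI2}, and Tanaka \cite{Tan} obtained a single pair which works for every $M>1$. The spaces in \cite{OAI1,Tan} contain Lipschitz-free spaces, hence $\ell_1$, and the theorem of \cite{OAI2} makes no assertion about the dual. Much of the positive theory, however, concerns spaces with separable duals. For instance, $\ell_p$ and $L_p$ with $1<p<\infty$ are determined by their Lipschitz structure \cite{HM}. So is $c_0$, and a space Lipschitz isomorphic to a subspace of $c_0$ embeds linearly into $c_0$ \cite{GKL}. We know of no earlier counterexample in which the duals were shown to be separable.

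Recall that a space is $c_0$-saturated if each of its infinite-dimensional subspaces contains an isomorphic copy of $c_0$. Our main result is the following.

\begin{tw}\label{main}
\begin{itemize}
\item[(a)] For every $M>1$ there are Banach spaces $X,Y$ with duals isomorphic to $\ell_1\oplus\ell_2$, and an $M$-bi-Lipschitz map of $X$ onto $Y$, such that $X$ contains a complemented copy of $\ell_2$ and $Y$ is $c_0$-saturated.
\item[(b)] For every $M>1$ there are subspaces $X,Y$ of $C(\om^\om)$ which are not linearly isomorphic, and an $M$-bi-Lipschitz map of $X$ onto $Y$.
\item[(c)] There are Lipschitz isomorphic spaces $X,Y$ with duals isomorphic to $\ell_1$ such that $c_0(\ell_2)$ embeds linearly into $X$ but not into $Y$.
\end{itemize}
\end{tw}

The space $C(\om^\om)$ comes immediately after $c_0$ in the isomorphic classification of separable $C(K)$ spaces. Part (b) cannot be improved by taking for $Y$ the whole of $C(\om^\om)$. This follows from our second result, a version of the nonlinear Banach--Stone theorem in which one of the two spaces is arbitrary.

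\begin{tw}\label{rigid}
Let $K$ be a locally compact space with $C_0(K)$ separable, let $X$ be a Banach space, and let $T:X\to C_0(K)$ be $M$-bi-Lipschitz with $M\leq1.003$. Then there is a linear isomorphism $A$ of $X$ onto $C_0(K)$ such that
$$\Lip(T-A)\leq306(M-1).$$
\end{tw}

Let us describe the proof of Theorem \ref{main} and what it owes to earlier work. We follow the plan of \cite{OAI1,OAI2}. One builds a bi-Lipschitz map $g:E\oplus U\to U$, which is a shift through slots depending on the point. One then lifts the correction $g(e,u)-u$ through a linear map $Q:Z\to U$, and concludes that $E\oplus Z$ is Lipschitz isomorphic to $Z$. Section 2 is a variant of their shift, and Fact \ref{transfer} is their absorption lemma, with a renorming added. The idea of norming $Z$ by cut-off and flattened coordinates of the correction also comes from \cite{OAI2}.

The new step is in Section 3. There we lift the correction to a \emph{twisted sum} of $U$ and a space $C_0(K)$ with $K$ countable. Thus the dual of $Z$ is known in advance. Linear liftings are excluded by the continuity of functions on $K$, together with a concentration argument for measures on the Hilbert cube. In the linear theory, twisted sums with $C(\om^\om)$ and strictly singular quotient maps go back to \cite{CCKY}. Both theorems are proved in Section 4.

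\section{A shift with moving slots}

We treat the three parts of Theorem \ref{main} together. Fix exponents $p,r$ and spaces $F_n$ with $F_{2n}=F_n$ in one of the following ways:
\begin{itemize}
\item[(a)] $p=r=2$ and $F_n=\Rz$;
\item[(b)] $p=\infty$, $r=2$ and $F_n=\ell_2^k$, where $k$ is the largest odd divisor of $n$;
\item[(c)] $p=r=\infty$ and $F_n=F$, where $F^*$ is isomorphic to $\ell_1$ and $F$ contains a copy of $\ell_2$ but no copy of $c_0$.
\end{itemize}
The space in (c) exists by a theorem of Freeman, Odell and Schlumprecht \cite{FOS}: if $X^*$ is separable and $X$ is totally incomparable with a space $V$, then $X$ embeds into a space which is totally incomparable with $V$ and has dual isomorphic to $\ell_1$. Direct sums with exponent $\infty$ are always $c_0$-sums, and $r'$ is the exponent conjugate to $r$.

Let $G_j$, $j\in\mathbb Z$, be pairwise disjoint finite sets. For $j\geq1$ the set $G_j$ is the grid $\{0,\frac1j,\dots,1\}^j$, and for $j\leq0$ it is a singleton. Put $\Lambda_n=\bigcup_{|j|\leq n}G_j$ and
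$$D_n=F_n\ \text{ for odd }n,\qquad D_{2n}=\ell_r(\Lambda_n;F_n),\qquad D=\Big(\sum_{n\geq1}D_n\Big)_p .$$
We write $D=E\oplus U$, where $E$ consists of the odd blocks and $U$ of the even ones. Let $\Pi$ be the projection onto $U$ and $P_m$ the projection onto the first $m$ blocks, with $P_0=0$. Put
$$P_m^\perp=\Id-P_m,\qquad \rho_n(x)=\|P_{n-1}^\perp x\|.$$
A \emph{position} is a pair $(n,\lm)$ with $\lm\in\Lambda_n$. Its \emph{class} is the $j$ for which $\lm\in G_j$. For $u\in U$ we write $u(n,\lm)=u_{2n}(\lm)$, and supports are understood as sets of positions.

\begin{df}
Let $v_n,w_n\in\Rz^{\Lambda_n}$, $n\geq1$, satisfy
\begin{equation}\label{pairs}
\|v_n\|_r\leq1,\quad\|w_n\|_{r'}\leq2,\quad\langle v_n,w_n\rangle=1,\quad v_n=w_n\text{ if }r=2.
\end{equation}
Put $R_nx=x_n$ for odd $n$, and $R_{2n}x=\sum_\lm w_n(\lm)x_{2n}(\lm)$. The operator $S:D\to U$ given by
$$(Sx)_{2n}=x_{2n}+v_n\otimes(R_nx-R_{2n}x)$$
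is called a linear shift.
\end{df}

\noindent For a linear shift we have
\begin{equation}\label{block}
\|(Sx-\Pi x)_{2n}\|\leq2(\|x_n\|+\|x_{2n}\|),
\end{equation}
so $\|S-\Pi\|\leq4$ and $\|S\|\leq5$. Moreover $R_{2n}Sx=R_nx$. It follows that $S$ is invertible, with $x=S^{-1}y$ given by
\begin{equation}\label{inverse}
x_n=R_{2n}y\ \ (n\text{ odd}),\qquad x_{2n}=y_{2n}+v_n\otimes(R_{4n}y-R_{2n}y).
\end{equation}
Here $\|x_n\|\leq3\|y_n\|+2\|y_{2n}\|$, so $\|S^{-1}\|\leq5$. In settings (a) and (b) the blocks are Euclidean and
\begin{equation}\label{pyth}
\|(Sx)_{2n}\|^2=\big(\|x_{2n}\|^2-\|R_{2n}x\|^2\big)+\|R_nx\|^2 .
\end{equation}

To record the location of a point, fix a dense sequence $(d_l)$ in $D$ with $d_1=0$. Give $\Omega=[0,1]^\Nat$ the metric $d_\Omega(\om,\om')=\max_l|\om_l-\om'_l|/l$. Define a $1$-Lipschitz map $s:D\to\Omega$ by
$$s(x)_l=\frac{\|x-d_l\|}{1+\|x-d_l\|}.$$
For $\lm\in G_j$ let $\om^\lm=(\lm_1,\dots,\lm_j,0,0,\dots)$ if $j\geq1$, and $\om^\lm=\mathbf 1=(1,1,\dots)$ if $j\leq0$.

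\begin{tw}\label{shift}
Let $0<\eta\leq10^{-3}$. There is a bi-Lipschitz bijection $g:D\to U$ with $g(0)=0$ such that for all $x,x'\in D$ some linear shift $S$ satisfies
\begin{equation}\label{twopoint}
\|g(x)-g(x')-S(x-x')\|\leq120\eta\|x-x'\|.
\end{equation}
The map $q=g-\Pi$ is $5$-Lipschitz. There are also positive numbers $\gamma_j,\e_j$, $j\in\mathbb Z$, with $\gamma_j$ non-increasing, $\gamma_j\to0$ as $j\to+\infty$ and $\e_j\to0$ as $|j|\to\infty$, such that:
\begin{itemize}
\item[(i)] if $q(x)(n,\lm)\neq0$ and $\lm\in G_j$, then $d_\Omega(s(x),\om^\lm)\leq\e_j$;
\item[(ii)] if $q(x)(n,\lm)\neq0$, $\lm\in G_j$ and $j<n$, then $\rho_n(x)\geq\gamma_{j+2}$;
\item[(iii)] if $\zeta\in U^*$, $\|\zeta\|\leq1$, and every $(n,\lm)\in\supp\zeta$ has class at least $j$ and satisfies $n>-j$, then $|\zeta\circ q|\leq4\gamma_j$ on $D$.
\end{itemize}
\end{tw}

\begin{proof}
\emph{The slots.} For $j\geq1$ and $\lm\in G_j$ let
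$$\psi_\lm(\om)=\big(1-j\max_{l\leq j}|\om_l-\lm_l|\big)_+ .$$
The vector $\psi=(\psi_\lm)_{\lm\in G_j}$ always has an entry not less than $\frac12$. If $r=2$, put $v^j=w^j=\psi/\|\psi\|_2$. If $r=\infty$, put
$$v^j=\min(1,4\psi),\qquad w^j=\frac{(\psi-\frac14)_+}{\|(\psi-\frac14)_+\|_1}.$$
These are Lipschitz maps of $\Omega$ into the unit spheres of $\ell_r(G_j)$ and $\ell_{r'}(G_j)$, and $\langle v^j,w^j\rangle=1$. Let $L_j$ bound their Lipschitz constants. For $j\leq0$ put $v^j=w^j=1\in\Rz^{G_j}$.

Let $\kappa(t)=\cos(\pi t/2)$ for $|t|\leq1$ and $\kappa(t)=0$ otherwise. Set
$$v(\om,\tau)=\sum_j\kappa(\tau-j)v^j(\om),\qquad w(\om,\tau)=\sum_j\kappa(\tau-j)w^j(\om).$$
At most two terms are nonzero, and $\sum_j\kappa(\tau-j)^2=1$. So for $|\tau|\leq n$ this is a pair in $\Rz^{\Lambda_n}$ satisfying (\ref{pairs}). Both vectors are $3$-Lipschitz in $\tau$.

The function $\sigma(t)=\eta/(t(2+|\log t|))$ decreases on $(0,\infty)$. Its integral diverges both at $0$ and at $\infty$, whereas
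\begin{equation}\label{energy}
\int_0^\infty2t\sigma(t)^2\,dt=2\eta^2 .
\end{equation}
Choose $1>\beta_1>\alpha_1>\beta_2>\alpha_2>\dots>0$ with $\sigma(\beta_j)\geq L_j$ and $\int_{\alpha_j}^{\beta_j}\sigma=1$. Let $\theta$ be the continuous function on $(0,\infty)$ with $\theta(1)=0$ whose derivative is $-\sigma$ on $(1,\infty)$ and on the intervals $(\alpha_j,\beta_j)$, and which is constant on each gap between them. It is non-increasing and maps $(0,\infty)$ onto $\Rz$. Put $\theta(0)=+\infty$. Note that
\begin{equation}\label{Lj}
j\geq1,\ t>0,\ \theta(t)>j-1\quad\Longrightarrow\quad L_j\leq\sigma(t).
\end{equation}
Let $\tau_n(x)=\max(-n,\min(n,\theta(\rho_n(x))))$. This is a continuous function on $D$. Let $S_x$ be the linear shift with the pairs
$$v_n(x)=v(s(x),\tau_n(x)),\qquad w_n(x)=w(s(x),\tau_n(x)),$$
and define $g(x)=S_xx$.

\emph{The estimate.} Let $\delta=\|x-x'\|$ and suppose that $0<\rho_n(x)\leq\rho_n(x')$. Changing first $s(x)$ to $s(x')$, by means of (\ref{Lj}), and then $\tau_n(x)$ to $\tau_n(x')$, we get
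\begin{equation}\label{slow}
\|v_n(x)-v_n(x')\|_r,\ \|w_n(x)-w_n(x')\|_{r'}\leq(2+3)\,\sigma(\rho_n(x))\,\delta .
\end{equation}
Let $S$ be the linear shift whose $n$-th pair is taken from whichever of $x,x'$ has the larger $\rho_n$, ties being resolved arbitrarily. Fix $y\in\{x,x'\}$. Put $\xi_n=\|y_n\|\sigma(\rho_n(y))$, with $\xi_n=0$ if $y_n=0$.

By (\ref{slow}) and the monotonicity of $\sigma$, the values of $R_ny$ computed for $S$ and for $S_y$ differ by at most $5\delta\xi_n$. The change of $v_n$ contributes at most $10\delta(\xi_n+\xi_{2n})$ to the block $2n$. Therefore
$$\|(S_yy-Sy)_{2n}\|\leq15\delta(\xi_n+\xi_{2n}).$$
Write $\rho_n=\rho_n(y)$. For $p=2$ we have $\|y_n\|^2=\rho_n^2-\rho_{n+1}^2$, so $\xi_n^2\leq\int_{\rho_{n+1}}^{\rho_n}2t\sigma^2$. For $p=\infty$ we have $\xi_n^2\leq\int_0^{\rho_n}2t\sigma^2$. In both cases $\|(\xi_n)\|_p\leq2\eta$ by (\ref{energy}). Hence $\|g(y)-Sy\|\leq60\eta\delta$, which gives (\ref{twopoint}). As $120\eta<\frac15$, the map $g$ is a bi-Lipschitz embedding, and $\Lip q\leq5$.

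\emph{Surjectivity.} Fix $y\in U$. A point $a=(\om,(\tau_n))$ of the compact convex set $\Omega\times\prod_n[-n,n]$ determines the linear shift $S^a$ with pairs $v(\om,\tau_n),w(\om,\tau_n)$. By (\ref{inverse}), the blocks of $x(a)=(S^a)^{-1}y$ are continuous in $a$ and dominated by $3\|y_n\|+2\|y_{2n}\|$. So $x(a)$ is continuous in norm. By the Schauder--Tychonoff theorem, the map $a\mapsto(s(x(a)),(\tau_n(x(a))))$ has a fixed point. For this point $g(x(a))=y$.

\emph{Supports.} Put $\gamma_j=\sup\{t:\theta(t)>j-1\}$. Suppose that $q(x)(n,\lm)\neq0$ with $\lm\in G_j$. Then $|\tau_n(x)-j|<1$. If $j<n$, this implies $\theta(\rho_n(x))<j+1$, which gives (ii). If $j>-n$, it implies $\theta(\rho_n(x))>j-1$, so $\rho_n(x)\leq\gamma_j$. For (iii), apply this to a position in $\supp\zeta\cap\supp q(x)$ with the least $n$. By (\ref{block}), $|\zeta(q(x))|\leq4\rho_n(x)\leq4\gamma_j$.

For $j\geq1$, (i) holds with $\e_j=1/j$, because $\psi_\lm(s(x))>0$. For $j\leq0$, (ii) gives $\|x\|\geq\gamma_{j+2}$. This proves (i), since $\gamma_j\to\infty$ as $j\to-\infty$ and $s(x)\to\mathbf1$ as $\|x\|\to\infty$.
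\end{proof}

\section{Lifting the correction to a twisted sum}

We keep the map $q$ from Theorem \ref{shift}. The aim of this section is to prove the following.

\begin{tw}\label{twisted}
There are a Banach space $Z$, a linear quotient map $Q:Z\to U$ and a $5$-Lipschitz map $\Gamma:D\to Z$ such that:
\begin{itemize}
\item[(i)] $Q\Gamma=q$.
\item[(ii)] $\ker Q$ is isometric to $C_0(K)$ for a countably infinite locally compact space $K$. In particular $Z^*$ is isomorphic to $\ell_1\oplus U^*$.
\item[(iii)] Let $V$ be $c_0$ or a separable Hilbert space, and let $J:V\to Z$ be a bounded operator. Then $\|P_m^\perp QJ\|\to0$ as $m\to\infty$, and there is an operator $J':V\to\ker Q$ with $\|J-J'\|\leq2\|QJ\|$.
\end{itemize}
\end{tw}

For a real function $f$ on $D$ put
$$\lip f(x)=\limsup_{x'\to x}\frac{|f(x')-f(x)|}{\|x'-x\|}.$$
If $\lip f\leq C$ everywhere, then $f$ is $C$-Lipschitz, as one sees on segments.

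We first fix a sequence $\mathcal N$ of finitely supported functionals of norm one on $U$. In setting (a) we take, for each nonempty finite set of positions, a finite $\frac12$-net of the unit functionals supported in it. In setting (b) we do the same, but only for sets of positions lying in a single block. In setting (c) we take, at each single position, a countable dense subset of the unit sphere of $F^*$. In all cases:
\begin{itemize}
\item[(N1)] the restriction of $\zeta\in\mathcal N$ to any set $I$ of positions has norm $(\sum_{(n,\lm)\in I}\|\zeta(n,\lm)\|^2)^{1/2}$;
\item[(N2)] for each finitely supported $u\neq0$ there is $\zeta\in\mathcal N$ with $\supp\zeta\subset\supp u$ and $\zeta(u)\geq\frac12\|u\|$.
\end{itemize}

\begin{df}
A test is a quadruple $\iota=(m,\zeta,L,H)$, where
\begin{itemize}
\item $m\in\Nat$ (the level of $\iota$);
\item $\zeta$ is one of the first $m$ members of $\mathcal N$, and $\zeta P_m=\zeta$;
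\item $L\in\{\frac1m,\dots,\frac12,1,2,\dots,m\}$;
\item $H$ is a union of at most $m$ intervals $[i/m^2,(i+2)/m^2]$, $i\in\mathbb Z$, each of which meets $[-b,b]$, where $b=\max_{l\leq m}|\zeta(q(d_l))|$.
\end{itemize}
\end{df}

\noindent There are only finitely many tests of each level. We write $m_\iota,\zeta_\iota,L_\iota$ for the entries of $\iota$. Given a test, put $\Delta_m(x)=\min_{l\leq m}\|x-d_l\|$ and
$$f=\zeta\circ q,\qquad h=(b-L\Delta_m)_+,\qquad\tilde f=\max(-h,\min(f,h)),$$
$$\varphi_\iota(x)=\int_0^{\tilde f(x)}\chi_{\Rz\setminus H}(t)\,dt .$$
Thus $f$ is cut off away from $d_1,\dots,d_m$, and then each interval of $H$ is collapsed to a point. We have $\lip\varphi_\iota\leq\max(\lip f,L)$. The function $\varphi_\iota$ vanishes wherever $f=0$, in particular at $0$, and wherever $\Delta_m\geq b/L$. Since $|f|\leq b+5\Delta_m$ and $H$ has measure at most $2/m$,
\begin{equation}\label{approx}
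|\varphi_\iota(x)-\zeta(q(x))|\leq\frac2m+(5+L)\Delta_m(x).
\end{equation}

\begin{df}
For $N\in\Nat$ let $K_N$ be the family of all sets of tests $t=\{\iota_1,\dots,\iota_k\}$, $0\leq k\leq N$, such that
\begin{itemize}
\item $\zeta_{\iota_{i+1}}P_{m_{\iota_i}}=0$ for $i<k$;
\item $L_{\iota_i}\leq N$ and $\Lip(\varphi_{\iota_1}+\dots+\varphi_{\iota_i})\leq N^{1/8}$ for $i\leq k$.
\end{itemize}
\end{df}

\noindent The first condition makes the levels increase strictly. Give $K_N$ the topology of pointwise convergence of characteristic functions. If $t_n\in K_N$ converge pointwise to a set $t$, then $t$ is an initial segment of $t_n$ for large $n$, because each level is finite. So $t\in K_N$. Hence $K_N$ is a countable compact space, and its $(N+1)$-st derived set is empty.

For $z=(u,(a_N)_{N\geq1})$ with $u\in U$ and $a_N\in C(K_N)$, put
$$\Phi_{N,t}(z)=a_N(t)+\sum_{\iota\in t}\zeta_\iota(u),\qquad\|z\|_N=N^{-1/4}\sup_{t\in K_N}|\Phi_{N,t}(z)|.$$
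Let $Z$ be the space of those $z$ for which $\|z\|_N\to0$, with
$$\|z\|=\max\big(\|u\|,\ \sup_N\|z\|_N\big),\qquad Qz=u .$$
Since $\|a_N\|_\infty\leq(N^{1/4}+N)\|z\|$, the space $Z$ is complete.

\begin{lem}\label{lifts}
Statements {\rm(i)} and {\rm(ii)} of Theorem \ref{twisted} hold. Moreover, for each $m$ there is a linear isometry $\Xi_m:P_mU\to Z$ with $Q\Xi_m=\Id$.
\end{lem}

\begin{proof}
For $u\in P_mU$ let $\Xi_mu=(u,(a_N))$, where
$$a_N(t)=-\sum_{\iota\in t,\ m_\iota\leq m}\zeta_\iota(u).$$
This function involves finitely many tests, so it is continuous. Among the members of $t$ of level greater than $m$, only the first can have $\zeta_\iota(u)\neq0$. Hence $|\Phi_{N,t}(\Xi_mu)|\leq\|u\|$, and $\Xi_m$ is an isometry into $Z$. As $\bigcup_mP_mU$ is dense, $Q$ is a quotient map.

The kernel of $Q$ is isometric to $(\sum_NC(K_N))_{c_0}=C_0(K)$, where $K$ is the disjoint union of the spaces $K_N$. So $Z^*/Q^*U^*$ is isometric to $\ell_1$, and the lifting property of $\ell_1$ gives (ii).

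Define $\Gamma(x)=(q(x),(a_N))$, where now
$$a_N(t)=\sum_{\iota\in t}\big(\varphi_\iota(x)-\zeta_\iota(q(x))\big).$$
The sum has at most $N$ terms. By (\ref{approx}) and $L_\iota\leq N$, they tend to $0$ uniformly as the level grows. Thus $a_N$ is a uniform limit of continuous functions on $K_N$. Finally $\Phi_{N,t}\Gamma=\sum_{\iota\in t}\varphi_\iota$, so
$$\|\Gamma(x)-\Gamma(x')\|_N\leq N^{-1/8}\|x-x'\|.$$
Since $\Gamma(0)=0$, the map $\Gamma$ takes values in $Z$, and it is $5$-Lipschitz.
\end{proof}

The next lemma is the heart of the argument.

\begin{lem}\label{growth}
Let $(z_k)$ be weakly null in $Z$, and suppose that $\|P_k^\perp Qz_k\|>8\delta>0$ for all $k$. Then for every sufficiently large $N$ there are $k_1<\dots<k_N$ with
$$\|z_{k_1}+\dots+z_{k_N}\|\geq\frac\delta2N^{3/4}.$$
\end{lem}

\begin{proof}
\emph{Step 1: detecting functionals.} Let $u_k$ be a restriction of $P_k^\perp Qz_k$ to finitely many positions, with $\|u_k\|>8\delta$. It may happen that, for some $j_0\geq0$ and infinitely many $k$, the part of $u_k$ in the classes $|j|\leq j_0$ has norm at least $4\delta$. Otherwise, for every $j_0$ and all large $k$, the part of $u_k$ in the classes $j>j_0$ or the part in the classes $j<-j_0$ has norm at least $2\delta$.

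By (N2), after restricting $k$ to an infinite set, we obtain $\zeta_k\in\mathcal N$ with
$$\zeta_kP_k=0,\qquad\zeta_k(Qz_k)\geq\delta,$$
such that one of the following holds:
\begin{itemize}
\item[(1)] all classes occurring in $\supp\zeta_k$ lie in a fixed interval $[-j_0,j_0]$;
\item[(2)] the least class occurring in $\supp\zeta_k$ tends to $+\infty$;
\item[(3)] the greatest class occurring in $\supp\zeta_k$ tends to $-\infty$.
\end{itemize}
Put $f_k=\zeta_k\circ q$. Let $\nu_k$ be the probability measure on $\Omega$ obtained by placing the mass $\|\zeta_k(n,\lm)\|^2$ at $\om^\lm$, for every position $(n,\lm)$. Passing to a further subsequence, we may assume that $\nu_k\to\nu$ weak$^*$.

\emph{Step 2: localization.} We claim that there is an integer $C\geq5$ such that for each $N\geq C$ some closed set $W\subset\Omega$ has the following property.
\begin{itemize}
\item[($*$)] Let $O\supset W$ be open. For every large $k$, and then for every large $m$, there are a test $\iota=(m,\zeta_k,L,H)$ with $L\leq C$ and an open set $O'$ with $W\subset O'\subset O$, such that $\lip\varphi_\iota(x)\leq1/N$ if $s(x)\notin O$, and $\lip\varphi_\iota(x)=0$ if $s(x)\in O'$.
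\end{itemize}
For $\om\in\Omega$ write $\bar\om_l=\om_l/(1-\om_l)\in[0,\infty]$. If $\om=s(x)$, then $\bar\om_l=\|x-d_l\|$.

In case (1) let $\gamma=\gamma_{j_0+2}/2$, choose an integer $C\geq\max(5,8\gamma_{-j_0}/\gamma)$, and put
$$W=\{\om:\bar\om_l\geq\gamma\text{ for all }l\}.$$
The compact set $\Omega\setminus O$ is covered by finitely many of the open sets $\{\bar\om_l<\gamma\}$, say by those with $l\leq l_0$. Take $n_0>j_0$ with $\rho_{n_0}(d_l)<\gamma$ for $l\leq l_0$, and let $k\geq2n_0$. By Theorem \ref{shift}(ii), $f_k$ vanishes on the open balls of radius $\gamma$ around $d_1,\dots,d_{l_0}$. These balls cover $s^{-1}(\Omega\setminus O)$.

Take $L=C$ and $H=\emptyset$. Then $\varphi_\iota$ vanishes on the same balls. By Theorem \ref{shift}(iii), $b\leq4\gamma_{-j_0}$, so $b/L\leq\gamma/2$. Hence $\varphi_\iota$ also vanishes on $s^{-1}(O')$, where
$$O'=\{\om\in O:\bar\om_l>\gamma/2\text{ for }l\leq m\}.$$
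This proves ($*$) in case (1).

In cases (2) and (3) let $C=5$, $L=1/N$, $\alpha=(5N)^{-2}$, and
$$W=\{\om:\nu(\{\om\})\geq\alpha\}.$$
This set is finite, possibly empty. Cover $\Omega\setminus O$ by finitely many open balls $B$ such that the closed concentric balls $2B$ of doubled radius satisfy $\nu(2B)<\alpha$. For large $k$ we have $\nu_k(2B)<\alpha$ for each of them. Also, for large $k$, the number $\e_j$ is smaller than all their radii for every class $j$ occurring in $\supp\zeta_k$.

Let $s(x),s(x')\in B$. By Theorem \ref{shift}(i), every position $(n,\lm)\in\supp\zeta_k$ at which $q(x)-q(x')$ is nonzero has $\om^\lm\in2B$. So (N1) gives
$$|f_k(x)-f_k(x')|\leq\nu_k(2B)^{1/2}\,\|q(x)-q(x')\|\leq\frac1N\|x-x'\|.$$
Since $L=1/N$, the first inequality in ($*$) holds for every choice of $m\geq N$ and $H$.

It remains to make $\varphi_\iota$ constant on the preimage of a neighbourhood of each $\om\in W$. Consider first the points with $\inf_l\bar\om_l>0$. For large $k$ and every $m$, these satisfy
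$$Nb<\inf_l\bar\om_l .$$
In case (2) this is because $\sup|f_k|\to0$ by Theorem \ref{shift}(iii). In case (3) it is because $W=\{\mathbf1\}$, so the infimum is infinite. These points therefore lie in the open set $\{\bar\om_l>Nb\text{ for }l\leq m\}$, and $\varphi_\iota$ vanishes on its preimage.

Now let $\om\in W$ and $\inf_l\bar\om_l=0$. Choose $l$ with $\bar\om_l<1/(20m^2)$. The same inequality defines an open neighbourhood of $\om$, whose preimage is a ball around $d_l$. As $\tilde f$ is $5$-Lipschitz, it maps this ball into a single interval $[i/m^2,(i+2)/m^2]$. This interval meets $[-b,b]$, since $|\tilde f|\leq b$. Let $H$ be the union of the intervals so obtained, which is allowed for $m\geq|W|$. Then $\varphi_\iota$ is constant on each of these balls. Let $O'$ be the intersection of $O$ with the union of the neighbourhoods found above. This proves ($*$).

\emph{Step 3: induction.} Fix $N$ with $N^{1/8}\geq C+1$. We choose numbers $k_1<\dots<k_N$, tests $\iota_i$ with $\zeta_{\iota_i}=\zeta_{k_i}$, and open sets $\Omega=O_0\supset O_1\supset\dots\supset O_N\supset W$. At stage $i$ we apply ($*$) with $O=O_{i-1}$, put $O_i=O'$, and require $k_i\geq m_{\iota_{i-1}}$ if $i>1$.

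Any such choice gives $t_i=\{\iota_1,\dots,\iota_i\}\in K_N$. Indeed, for a given $x$ there is at most one $i$ with $s(x)\in O_{i-1}\setminus O_i$. For this $i$ we have $\lip\varphi_{\iota_i}(x)\leq C$, and for all others $\lip\varphi_{\iota_i}(x)\leq1/N$. So every partial sum of these functions is $(C+1)$-Lipschitz.

Put $t_0=\emptyset$, $y_0=0$ and $y_i=z_{k_1}+\dots+z_{k_i}$. At stage $i$ we first take $k_i$ so large that also
$$|\Phi_{N,t_{i-1}}(z_{k_i})|\leq\delta/8,\qquad|\zeta_{k_i}(Qy_{i-1})|\leq\delta/8 .$$
This is possible because $(z_k)$ is weakly null and $\zeta_kP_k=0$. Now $y_i$ is fixed; let $a$ be its component in $C(K_N)$. As the level of $\iota_i$ tends to infinity, $t_i\to t_{i-1}$ in $K_N$. We take the level so large that $|a(t_i)-a(t_{i-1})|\leq\delta/4$. Then
\begin{align*}
\Phi_{N,t_i}(y_i)&=\Phi_{N,t_{i-1}}(y_i)+\big(a(t_i)-a(t_{i-1})\big)+\zeta_{k_i}(Qy_i)\\
&\geq\Phi_{N,t_{i-1}}(y_{i-1})-\frac\delta8-\frac\delta4+\delta-\frac\delta8 .
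\end{align*}
Hence $\Phi_{N,t_N}(y_N)\geq N\delta/2$, and $\|y_N\|\geq\frac\delta2N^{3/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twisted}]
By Lemma \ref{lifts}, only (iii) is left. The norms $\|P_m^\perp QJ\|$ are non-increasing, and on each finite-dimensional subspace of $V$ the operators $P_m^\perp QJ$ tend to $0$ in norm. Suppose that $\|P_m^\perp QJ\|>9\delta>0$ for all $m$. Then $V$ is $c_0$ or $\ell_2$, and we can choose successive finitely supported vectors $e_k$ in its unit ball with $\|P_k^\perp QJe_k\|>8\delta$. The sequence $z_k=Je_k$ is weakly null, and any $N$ of its terms have a sum of norm at most $\|J\|\sqrt N$. This contradicts Lemma \ref{growth}.

Now choose $0=m_0<m_1<\dots$ with $\|P_{m_i}^\perp QJ\|\leq2^{-i}\|QJ\|$, and put
$$J'=J-\sum_{i\geq0}\Xi_{m_{i+1}}(P_{m_{i+1}}-P_{m_i})QJ .$$
Then $QJ'=0$ and $\|J-J'\|\leq2\|QJ\|$.
\end{proof}

\section{Applications}

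The following fact is \cite[Section 2]{OAI2}, together with a choice of norms which preserves the constant.

\begin{fakt}\label{transfer}
Let $|\cdot|\geq\|\cdot\|$ be an equivalent norm on $D$ for which $g:D\to U$ is $M$-bi-Lipschitz, where $M>1$. Let $\beta=(M-1)/(5M)$. Let $X=E\oplus Z$ and $Y=Z$, with the equivalent norms
$$\|(e,z)\|_X=\max(|e+Qz|,\beta\|z\|),\qquad\|z\|_Y=\max(|Qz|,\beta\|z\|).$$
Then $T(e,z)=z+\Gamma(e+Qz)$ is an $M$-bi-Lipschitz map of $X$ onto $Y$.
\end{fakt}

\begin{proof}
We have $QT(e,z)=g(e+Qz)$. Given $y\in Z$, write $x=g^{-1}(Qy)=e+u$ with $e\in E$ and $u\in U$, and put $z=y-\Gamma(x)$. Then $Qz=g(x)-q(x)=u$. So $(e,z)$ is a preimage of $y$, and the identity for $QT$ shows that it is the only one. These formulas give $\Lip T\leq\max(M,1+5\beta)$ and $\Lip T^{-1}\leq\max(M,1+5\beta M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(a)}]
In setting (a) both $E$ and $U$ are isometric to $\ell_2$. By (\ref{pyth}), every linear shift is an isometry. So by (\ref{twopoint}), $g$ is $M$-bi-Lipschitz if $\eta$ is small. Take $X$ and $Y$ from Fact \ref{transfer}. Their duals are isomorphic to $\ell_1\oplus\ell_2$, and $E$ is complemented in $X$.

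By Theorem \ref{twisted}(iii), $QJ$ is compact for every operator $J:\ell_2\to Z$. An infinite-dimensional subspace on which $Q$ is an isomorphism would be a copy of $\ell_2$. Hence $Q$ is strictly singular. Every infinite-dimensional subspace of $Z$ therefore contains a normalized basic sequence $(z_k)$ with $\operatorname{dist}(z_k,\ker Q)=\|Qz_k\|\to0$. By the principle of small perturbations, a subsequence is equivalent to a basic sequence in $\ker Q$. This kernel is $C_0(K)$ with $K$ countable, so it is $c_0$-saturated \cite{PS}. Thus $Y$ is $c_0$-saturated.
\end{proof}

For the other two parts we need one more observation.

\begin{lem}\label{compact}
In settings {\rm(b)} and {\rm(c)}, let $J$ be an operator from a $c_0$-sum of Banach spaces $V_k$ into $Z$, and let $J_k=J|_{V_k}$. Then $\|QJ_k\|\to0$.
\end{lem}

\begin{proof}
Take any unit vectors $e_k\in V_k$. They span a copy of $c_0$; let $J_0$ be the restriction of $J$ to it. The spaces $F_n$ contain no copy of $c_0$, so every operator from $c_0$ to $F_n$ is compact, by the Bessaga--Pe\l czy\'nski theorem. Hence $P_mQJ_0$ is compact for each $m$. By Theorem \ref{twisted}(iii), $QJ_0$ is compact. So $\|QJe_k\|\to0$.
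\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(c)}]
In setting (c) both $E$ and $U$ are isometric to $c_0(F)$. This space contains $c_0(\ell_2)$, and its dual is isomorphic to $\ell_1$. So $X=E\oplus Z$ and $Y=Z$ have duals isomorphic to $\ell_1$. They are Lipschitz isomorphic by Fact \ref{transfer}.

Suppose that $J:c_0(\ell_2)\to Z$ is an isomorphic embedding. By Lemma \ref{compact} and Theorem \ref{twisted}(iii), there are operators $J'_k:\ell_2\to\ker Q$ with $\|J_k-J'_k\|\to0$. For large $k$ the operator $J_k'$ embeds $\ell_2$ into a $c_0$-saturated space, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(b)}]
In setting (b), $E$ is the $c_0$-sum of the spaces $\ell_2^k$ over odd $k$.

\emph{The spaces $E\oplus Z$ and $Z$ are not isomorphic.} Otherwise there would be operators $J:E\to Z$ and $R:Z\to E$ with $RJ=\Id$. As above, there are $J'_k:\ell_2^k\to\ker Q$ with $\|J_k-J'_k\|\to0$. Let $\pi_k$ be the projection of $E$ onto $\ell_2^k$. Then $\|\pi_kRJ'_k-\Id\|\to0$. So for large $k$ the identities of $\ell_2^k$ factor through $C_0(K)$ with uniformly bounded constants. This is impossible, since the projection constants of $\ell_2^k$ tend to infinity.

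\emph{Small distortion.} Fix $0<c<1$. Put
$$|x|=\sup_n\Big(\sum_{i\in\mathbb Z,\ 2^in\in\Nat}c^{|i|}\|x_{2^in}\|^2\Big)^{1/2}.$$
Then $\|x\|\leq|x|\leq C_c\|x\|$ for a constant $C_c$. Split each $\|x_n\|^2$ into the nonnegative terms $\|x_n\|^2-\|R_nx\|^2$ and $\|R_nx\|^2$. By (\ref{pyth}), a linear shift leaves the first term in place and moves the second from the block $n$ to the block $2n$. This changes its weight by a factor $c^{\pm1}$. Hence
$$c^{1/2}|x|\leq|Sx|\leq c^{-1/2}|x|.$$
Fix $1<M'<M$. Choose $c$ close to $1$ and then $\eta$ small. By (\ref{twopoint}), $g$ is $M'$-bi-Lipschitz for $|\cdot|$. Fact \ref{transfer} gives non-isomorphic spaces $X,Y$ and an $M'$-bi-Lipschitz map between them. It suffices to embed $X$ and $Y$ linearly into $C(\om^\om)$ with distortion arbitrarily close to $1$.

\emph{The embedding.} Let $\mathcal N_N$ be the compact space of subsets of $\mathcal N$ with at most $N$ elements, in the pointwise topology. Each block carries only finitely many members of $\mathcal N$, so $(\zeta(u))_{\zeta\in\mathcal N}\in c_0(\mathcal N)$ for all $u\in U$. Hence, for $z=(u,(a_N))\in Z$, the function
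$$(t,I)\mapsto N^{-1/4}\Big(a_N(t)+\sum_{\zeta\in I}\zeta(u)\Big)$$
is continuous on $K_N\times\mathcal N_N$. Let $K'_N$ be the closure of the set of pairs $(t,\{\zeta_\iota:\iota\in t\})$, $t\in K_N$. The norm of this function in $C(K'_N)$ is $\|z\|_N$. Consequently $X$ and $Y$ embed isometrically into
$$(D,|\cdot|)\oplus_\infty U\oplus_\infty\Big(\sum_NC(K'_N)\Big)_{c_0}.$$

The space $U$ is a $c_0$-sum of finite-dimensional spaces. Restricting the sums in the definition of $|\cdot|$ to $|i|\leq i_0$, with $i_0$ large, shows that $(D,|\cdot|)$ embeds almost isometrically into such a sum. So both spaces embed almost isometrically into $c_0$.

Each $K'_N$ is a countable compact space of finite Cantor--Bendixson height. By the Mazurkiewicz--Sierpi\'nski theorem it is homeomorphic to a closed interval of ordinals below $\om^\om$. Place these intervals consecutively in $[0,\om^\om)$, with one extra isolated point after each. Extension by zero then embeds $c_0\oplus_\infty(\sum_NC(K'_N))_{c_0}$ isometrically into $C(\om^\om)$.
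\end{proof}

We turn to Theorem \ref{rigid}. Its proof combines two known results. The first is the Lipschitz case of \cite[Theorem 3.5]{Gor}.

\begin{fakt}\label{gorak}
Let $\Psi$ be an $M_1$-bi-Lipschitz map of $C_0(K)$ onto itself, with $\Psi(0)=0$ and $M_1<\sqrt{16/15}$. Then there is an isometry $I$, given by composition with a homeomorphism of $K$ and multiplication by a continuous sign, such that $\|\Psi f-If\|\leq76(M_1-1)\|f\|$ for all $f$.
\end{fakt}

The second is the lifting theorem of Godefroy and Kalton \cite[Theorem 3.1]{GK}. Let $\mathcal F(X)$ be the Lipschitz-free space over $X$. A Lipschitz map $T$ from $X$ to a Banach space, with $T(0)=0$, has a linearization $\widehat T$ on $\mathcal F(X)$ of norm $\Lip T$.

\begin{fakt}\label{gk}
If $X$ is separable, there is a linear isometry $\Theta:X\to\mathcal F(X)$ with $\widehat{\Id_X}\,\Theta=\Id_X$.
\end{fakt}

\begin{proof}[Proof of Theorem \ref{rigid}]
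We may assume that $T(0)=0$. Put $\delta=76(M^2-1)<1$. For $y,y'\in X$ define
$$\Psi(f)=T\big(T^{-1}(f+Ty')+y-y'\big)-Ty .$$
This is an $M^2$-bi-Lipschitz map of $C_0(K)$ onto itself. It fixes $0$, and $\|\Psi f-f\|\leq2M\|y-y'\|$. So the isometry $I$ from Fact \ref{gorak} satisfies $\|If-f\|\leq\delta\|f\|+2M\|y-y'\|$. By homogeneity $\|I-\Id\|\leq\delta<1$, which for an isometry of this form means that $I=\Id$. Taking $f=T(y'+h)-Ty'$ we obtain
\begin{equation}\label{increments}
\big\|\big(T(y+h)-Ty\big)-\big(T(y'+h)-Ty'\big)\big\|\leq\delta M\|h\|.
\end{equation}

Fix an invariant mean on the additive group of $X$. Let $Bh\in C_0(K)^{**}$ be the weak$^*$ mean of the bounded function $y'\mapsto T(y'+h)-Ty'$. The map $B$ is additive and $\|Bh\|\leq M\|h\|$, so it is a bounded linear operator. By (\ref{increments}), $\Lip(T-B)\leq\delta M$.

The space $X$ is separable, so we can take $\Theta$ from Fact \ref{gk}. The operator $A=\widehat T\Theta$ has values in $C_0(K)$, and $A-B=\widehat{(T-B)}\,\Theta$ has norm at most $\delta M$. Hence
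$$\Lip(T-A)\leq2\delta M=152M(M+1)(M-1)\leq306(M-1).$$
Finally, $AT^{-1}=\Id-(T-A)T^{-1}$, and the last term has Lipschitz constant at most $306M(M-1)<1$. By the contraction principle $AT^{-1}$ is a bijection of $C_0(K)$. So $A$ is an isomorphism.
\end{proof}

\section{Final remarks}

Theorems \ref{main}(b) and \ref{rigid} together show a sharp difference between $C(\om^\om)$ and its subspaces when $M$ is close to $1$. The whole space keeps its isomorphic type among all Banach spaces, with an absolute threshold. For its subspaces no such threshold exists. We have not decided whether a space Lipschitz isomorphic to $C(\om^\om)$, with no restriction on $M$, must be linearly isomorphic to it. Nor do we know whether $C(\om^\om)$ can be replaced by $c_0$ in Theorem \ref{main}(b). The constant $1.003$ was not optimized.

The problem for separable reflexive spaces is not settled here either. The Lipschitz isomorphisms $X\to Y$ in parts (a) and (c) are nowhere G\^ateaux differentiable, since a derivative would embed $X$ linearly into $Y$. This cannot happen when $Y$ is reflexive. By \cite{HM}, two Lipschitz isomorphic separable reflexive spaces are isomorphic to complemented subspaces of each other. So a reflexive counterexample would have to be distinguished by a different kind of invariant from those used above.

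\end{document}
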